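\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd,hyperref}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{cons}[defn]{Construction}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\dstack}{\mathsf{d}C^{\infty}\mathsf{St}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mdim}{\operatorname{mdim}}

\title{Elliptic Moduli Problems on Infinite Coverings\\ and a Nonlinear $L^2$-Index Theorem}
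\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bounded solutions of nonlinear elliptic equations on a Galois covering of a closed manifold, with arbitrary deck group $\Gamma$. We show that the derived stack of such solutions has $\Gamma$-equivariant Kuranishi models with finitely many variables and equations per group element. For equations that are holomorphic in the unknown, we prove a nonlinear version of Atiyah's $L^2$-index theorem: if the index is $d>0$, then no system of side conditions of density less than $d$ can isolate a solution. No transversality, spectral gap or approximation property of $\Gamma$ is assumed. For amenable $\Gamma$, the solutions have metric mean dimension at least $2d$. We give two applications. For every group $\Gamma$ and every smooth connected complex variety $V$, an injective algebraic cellular automaton on $V^\Gamma$ is bijective. The Novikov conjecture holds for the fundamental group of every closed oriented aspherical smooth $4$-manifold with vanishing first Betti number.
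\end{abstract}

\tableofcontents

\section{Introduction}

The elliptic representability theorem of Steffens \cite{St} says that the solution stack of a nonlinear elliptic equation on a \emph{compact} manifold is locally the derived zero locus of a map $\R^{m+d}\to\R^m$, where $d$ is the index. If the equation is holomorphic in the unknown, this map may be taken holomorphic. Krull's principal ideal theorem then gives an existence statement: however obstructed a solution may be, it moves in a family of dimension at least the index. This paper asks what becomes of these two facts on an infinite covering of a compact manifold, where the linearization is no longer Fredholm and solution spaces are typically infinite dimensional. We have two aims.
\begin{enumerate}[$(1)$]
\item Find local models for the derived stack of bounded solutions that are finite \emph{per unit volume}, and whose virtual dimension is the $L^2$-index of Atiyah and Connes.
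\item Show that this virtual dimension is a lower bound for the actual size of the solution space, for an arbitrary deck group and without any hypothesis on the obstructions.
\end{enumerate}

Let $\Gamma$ be a countable group acting freely, properly and cocompactly on a manifold $M$. Fix a compact set $\mathcal{K}\subset M$ with $\Gamma\mathcal{K}=M$. In order to treat deformations of non-periodic solutions, we let the equation depend on a point $\omega$ of a compact metrizable $\Gamma$-space $\Omega$. On a first reading one may take $\Omega=*$. A \emph{uniform elliptic problem} is a $\Gamma$-equivariant continuous family of nonlinear differential operators
\[P_\omega(u)=p_\omega(j^ku),\qquad P_\omega(0)=0,\]
between sections of vector bundles $E_\omega$ and $F_\omega$ on $M$, whose linearizations $L_\omega$ at $u=0$ are elliptic. It is \emph{holomorphic} if the bundles are complex and $p_\omega$ is holomorphic on the fibres of the jet bundle. Its dependence on the point of $M$ is merely smooth, and $M$ need not be complex. Let $C_b^\infty$ denote sections with all derivatives bounded, and let $\mathcal{U}\subset C^\infty_b(E_\omega)$ be a neighbourhood of $0$ on which $P_\omega$ is defined. The stack of bounded solutions is the pullback
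\[
\begin{tikzcd}
\Sol_b(P_\omega)\ar[r]\ar[d] & \mathcal{U}\ar[d,"P_\omega"]\\
{*}\ar[r,"0"] & C^\infty_b(F_\omega)
\end{tikzcd}
\]
in the $\infty$-topos $\dstack$ of derived $C^\infty$-stacks. An invariant probability measure $\PP$ on $\Omega$ determines a von Neumann dimension $\dim_\PP$ and an $L^2$-index
\[\ind_\PP L=\dim_\PP\ker_{L^2}L-\dim_\PP\ker_{L^2}L^*.\]
For $\Omega=*$ this is the ordinary index on $M/\Gamma$, by Atiyah's theorem \cite{At}. In general it is given by Connes' index formula \cite{Co,MS}.

\begin{thm}[Lattice Kuranishi models]\label{thm:model}
Let $P$ be a uniform elliptic problem. There are integers $N$ and $m$, bounded idempotents $\Pi_\omega$ on $\ell^\infty(\Gamma)^N$, and smooth maps $\kappa_\omega$ from a ball in $\ell^\infty(\Gamma)^N$ to $\ell^\infty(\Gamma)^m$ with $\kappa_\omega(0)=0$, which have the following properties.
\begin{enumerate}[$(1)$]
\item The families $\Pi$ and $\kappa$ are $\Gamma$-equivariant. On bounded sets they are continuous in $(\omega,v)$ for the product topology. If $P$ is holomorphic, so is each $\kappa_\omega$.
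\item A neighbourhood of $0$ in $\Sol_b(P_\omega)$ is equivalent to the derived zero locus of $\kappa_\omega$ on a neighbourhood of $0$ in $\im\Pi_\omega$.
\item The idempotents $\Pi_\omega$ are uniformly bounded on $\ell^2(\Gamma)^N$, and $\dim_\PP(\im_{\ell^2}\Pi)-m=\ind_\PP L$ for every invariant $\PP$.
\end{enumerate}
\end{thm}

The dimension of a complex analytic germ is the least number of equations needed to isolate its base point. We use the same yardstick. A \emph{side condition} is a holomorphic equation $h(\omega,u)=0$ that is satisfied by $u=0$ and is imposed together with all its $\Gamma$-translates. Its \emph{density} is the probability that $h(\omega,\cdot)\not\equiv0$, and densities of several side conditions are added. Side conditions may involve additional randomness (Definition \ref{defn:side}). For example, asking a component of $u$ to vanish on a Bernoulli random subset of an orbit $\Gamma x_0$, with parameter $c$, is a side condition of density $c$. A \emph{random solution} is a $\Gamma$-invariant probability measure on the pairs $(\omega,u)$ with $P_\omega(u)=0$ that projects to $\PP$. Our main result is the following.

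\begin{thm}[Nonlinear $L^2$-index theorem]\label{thm:index}
Let $P$ be a holomorphic uniform elliptic problem with $d=\ind_\PP L>0$. There are constants $C,\delta_0>0$ such that the following hold for $0<\delta<\delta_0$.
\begin{enumerate}[$(1)$]
\item For every finite system of side conditions of density $c<d$ there is a random solution that obeys them and satisfies
\[\|u\|_{C^{k,\alpha}}\le C\delta\ \text{ almost surely},\qquad \EE\int_{\mathcal{K}}|u|^2\ \ge\ C^{-1}(d-c)\,\delta^2.\]
\item If $\Gamma$ is infinite and amenable, the solutions of norm at most $\delta$ have metric mean dimension at least $2d$ relative to $\Omega$.
\end{enumerate}
\end{thm}

\begin{ex}[Riemann--Roch for entire curves]
Let $X$ be any compact Hermitian manifold, let $\Omega$ be the space of $1$-Lipschitz holomorphic maps $f:\C\to X$, and let $\Gamma=\Z^2$. Choose a local addition on $X$ that is holomorphic on each tangent space. (Its inverse is obtained by patching holomorphic coordinates, centred at $x$ and tangent to the identity of $T_xX$, with a partition of unity in $x$.) Maps near $f$ have the form $z\mapsto e(z,u(z))$, where $u$ is a section of $f^*TX$ and $e$ is holomorphic in $u$. In a local holomorphic frame the Cauchy--Riemann equation reads $\bar\partial u+(\partial_ue)^{-1}\bar\partial_ze=0$. This is a holomorphic uniform elliptic problem, and its index is
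\[d=\int_\Omega\int_{[0,1]^2}f^*c_1(X)\,d\PP(f).\]
Thus entire curves with positive mean Chern number deform in families of metric mean dimension at least $2d$, even when $f^*TX$ has very negative quotients.
\end{ex}

\begin{rmk}[Relation to other work]
Representability for proper families is due to Steffens \cite{St} and, for pseudo-holomorphic curves, independently to Pardon \cite{Pa}. Savage \cite{Sa} has given a bornological treatment. Theorem \ref{thm:model} is Kuranishi's method, run with a uniform parametrix and combined with Steffens' comparison of smooth and derived pullbacks. The substance of this paper is Theorem \ref{thm:index} and the dimension theorem behind it.

The idea of measuring solution spaces on coverings by a dimension per unit volume is Gromov's \cite{Gr1}; see also \cite{LW}. Lower bounds of Riemann--Roch type for entire curves in projective space were proved by Tsukamoto and Matsuo--Tsukamoto \cite{Ts,MT}. They use positivity to make the linearization surjective and then apply an implicit function theorem. When $\Gamma$ can be approximated by finite objects, one can also hope to apply Krull's theorem to the approximations. Neither method is available in the generality of Theorem \ref{thm:index}.

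The device of moving by a Gaussian vector in a subspace, while freezing the coordinates that are close to the boundary, is borrowed from the partial colouring argument of Lovett and Meka \cite{LM}.
\end{rmk}

\subsubsection{A sketch of the proof of the index theorem}

Theorem \ref{thm:model} reduces us to an equivariant holomorphic system $h(v)=0$ on a polydisc with $N$ coordinates for each element of $\Gamma$. The $\ell^2$-kernel of $dh$ has von Neumann dimension at least $d$ at every invariant random point. There are two difficulties.
\begin{enumerate}
\item[$(P1)$] Vectors in this kernel need not integrate to solutions. The zero set may be non-reduced, and $dh$ need not have closed range.
\item[$(P2)$] For a general group there is no finite dimensional truncation in which to count equations.
\end{enumerate}
We avoid $(P2)$ by working with invariant probability measures on the polydisc, which form a compact set. Among them we maximize
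\[\EE|v(1)|^2-\varepsilon^{-1}\,\EE|h(v)(1)|^2 .\]
Holomorphy takes care of $(P1)$. Replace $v$ by $v+\zeta\xi$, where $\xi$ is a Gaussian field in the kernel and $\zeta$ is uniform on a circle of radius $t$. The first term grows by $t^2$ times a von Neumann dimension. The second changes by only $o(t^2)$, because the quadratic term of $h$ carries the phase $\zeta^2$ and so is orthogonal to $h(v)$. At a maximum, therefore, the kernel must be used up by coordinates that lie on the boundary of the polydisc. Letting $\varepsilon\to0$ gives an exact random solution with at least $d$ boundary coordinates per site on average.

\subsubsection{Two applications}

Let $V$ be a complex algebraic variety. An \emph{algebraic cellular automaton} is a map $\tau:V^\Gamma\to V^\Gamma$ of the form $\tau(x)(g)=\varphi\big((x(gs))_{s\in\Sigma}\big)$, where $\Sigma\subset\Gamma$ is finite and $\varphi:V^\Sigma\to V$ is a morphism. For $\Gamma=1$, the Ax--Grothendieck theorem says that an injective $\tau$ is surjective. Gromov \cite{Gr2} extended this to infinite groups under approximation hypotheses, which are the origin of the notion of a sofic group; see also \cite{CC}. Whether such hypotheses are needed is the algebraic form of Gottschalk's surjunctivity problem, whose original form concerns finite $V$. For smooth connected $V$ they are not needed.

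\begin{thm}[Ax--Grothendieck for all groups]\label{thm:ax}
Let $\Gamma$ be any group and let $V$ be a smooth connected complex algebraic variety. Every injective algebraic cellular automaton on $V^\Gamma$ is bijective, and its inverse is an algebraic cellular automaton.
\end{thm}

For linear automata this amounts to Kaplansky's theorem that $\C\Gamma$ is stably finite \cite{Ka}, which we use in the proof.

Theorem \ref{thm:index} has content even for linear equations. Atiyah's theorem produces solutions that decay at infinity. Ours are bounded and statistically invariant, so closed $2$-forms of this kind can serve as the curvature of almost flat bundles.

\begin{thm}\label{thm:novikov}
Let $X$ be a closed oriented aspherical smooth $4$-manifold with $\chi(X)>0$, and let $\Gamma=\pi_1(X)$. Then the assembly map $K_0(B\Gamma)\to K_0(C^*_{\max}\Gamma)$ is rationally injective. In particular, if $b_1(X)=0$, then $\Gamma$ satisfies the Novikov conjecture on higher signatures.
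\end{thm}

When $b_2(X)\neq0$, the top cohomology class is a product of classes of degree two and the statement is known \cite{CGM,Ma,HS}. The new case is that of rational homology spheres, where there are no such classes. Aspherical homology $4$-spheres exist \cite{RT}.

\subsubsection{The scope of the results}

We do not construct virtual fundamental classes in the non-proper setting. Moreover, Theorem \ref{thm:index} is false for equations that are only smooth in the unknown.

\begin{ex}
Let $M=\C$ and $\Gamma=\Z^2$. Let $u$ be a section of the pullback of a line bundle of degree $d>0$ on $\C/\Z^2$, and let $f$ be a function. The problem $P(u,f)=(\bar\partial u,\ \Delta f-|u|^2)$ has index $d$. For a bounded random solution, integrating the expectation of the second equation over the torus gives $u=0$. Then $f$ is constant, and side conditions of arbitrarily small density force $f=0$.
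\end{ex}

\subsection{Overview of contents}
\subsubsection*{Section 2}
We recall von Neumann dimension and prove the dimension theorem for holomorphic subshifts. No differential equations appear here.
\subsubsection*{Section 3}
We construct lattice Kuranishi models and prove Theorems \ref{thm:model} and \ref{thm:index}.
\subsubsection*{Sections 4 and 5}
We prove Theorems \ref{thm:ax} and \ref{thm:novikov}. Section 4 depends only on Section 2.

\subsection*{Notation and conventions}
\begin{itemize}
\item The identity of $\Gamma$ is $1$. The group acts on functions on itself by $(\gamma v)(g)=v(\gamma^{-1}g)$.
\item A \emph{$\Gamma$-space} is a compact metrizable space with a continuous action. Measures are Borel probability measures, and $\EE$ denotes expectation.
\item We fix $0<\alpha<1$. The spaces $C_b^{j,\alpha}$ and $H^j$ are the uniform H\"older spaces and the $L^2$ Sobolev spaces for invariant metrics and connections.
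\end{itemize}

\section{Preliminaries on holomorphic subshifts}

\subsection{Von Neumann dimension}

Let $\mu$ be an invariant measure on a $\Gamma$-space $Y$. A \emph{field of subspaces} is a measurable family of closed subspaces $H_y\subset\ell^2(\Gamma)^N$ with $H_{\gamma y}=\gamma H_y$. Writing $e_{g,i}$ for the standard basis, its dimension is
\[\dim_\mu H=\int_Y\sum_{i=1}^N\|\mathrm{pr}_{H_y}e_{1,i}\|^2\,d\mu(y).\]
This is the trace of a projection in the finite von Neumann algebra of bounded equivariant families of operators on $\ell^2(\Gamma)^N$. It is unchanged by pulling $H$ back along an equivariant measure preserving map. We use the following standard facts \cite{Co,MS}.

\begin{lem}\label{lem:dim}
\begin{enumerate}[$(1)$]
\item Dimension is invariant under bounded equivariant isomorphisms.
\item $\dim_\mu(H\cap H'^{\perp})\ge\dim_\mu H-\dim_\mu H'$.
\item Let $y\mapsto\xi_y\in\ell^2(\Gamma)^N$ be measurable and zero outside $A\subset Y$. Then the closed span of the vectors $\gamma\xi_{\gamma^{-1}y}$, $\gamma\in\Gamma$, has dimension at most $\mu(A)$.
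\end{enumerate}
\end{lem}

\begin{proof}
All three follow because the left and right supports of an affiliated operator have the same trace. For $(2)$, apply this to $\mathrm{pr}_{H'}\mathrm{pr}_H$. For $(3)$, rescale so that $\|\xi_y\|\le1$. Then $e_\gamma\mapsto\gamma\xi_{\gamma^{-1}y}$ is square integrable for the trace, hence affiliated. Its right support is at most $1_A$, and its left support is the span in question.
\end{proof}

\subsection{The dimension theorem}

Fix a $\Gamma$-space $\Omega$ with an invariant measure $\PP$. Let $\D_r\subset(\C^N)^\Gamma$ be the closed polydisc of radius $r$. It is compact in the product topology.

\begin{defn}
An \emph{observable} is a continuous function $h:\Omega\times\D_2\to\C$ with $h(\omega,0)=0$ that is holomorphic in each coordinate $v_i(g)$ separately. Its \emph{density} is $\PP\{\omega:h(\omega,\cdot)\not\equiv0\}$.
\end{defn}

Let $v,\xi\in\D_1$. The function $\zeta\mapsto h(\omega,v+\zeta\xi)$ is holomorphic on the unit disc when $\xi$ has finite support, and hence for all $\xi$ by uniform approximation. By Cauchy's estimate, its derivative at $0$ is
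\begin{equation}\label{eq:rows}
dh(\xi)=\sum_{g,i}\frac{\partial h}{\partial v_i(g)}\,\xi_i(g),\qquad\text{where}\quad\sum_{g,i}\Big|\frac{\partial h}{\partial v_i(g)}\Big|\le\sup|h|.
\end{equation}

\begin{defn}
Let $\mathbf{h}=(h_1,\dots,h_r)$ be a finite system of observables. Let $Z(\mathbf{h})\subset\Omega\times\D_1$ be the common zero set of all the translates $h_j\circ\gamma^{-1}$. For \emph{any} $(\omega,v)\in\Omega\times\D_1$, let $T_{(\omega,v)}\subset\ell^2(\Gamma)^N$ be the common kernel of their differentials. Let $\mathcal{P}$ be the set of invariant measures on $\Omega\times\D_1$ that project to $\PP$. We say that $\mathbf{h}$ has \emph{virtual dimension at least $d$} if $\dim_\mu T\ge d$ for all $\mu\in\mathcal{P}$.
\end{defn}

\begin{rmk}\label{rmk:count}
The empty system has virtual dimension $N$. By Lemma \ref{lem:dim}, adding observables of total density $c$ lowers the virtual dimension by at most $c$.
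\end{rmk}

\begin{thm}[Dimension theorem]\label{thm:krull}
Suppose that $\mathbf{h}$ has virtual dimension at least $d$. Then there is a measure $\mu\in\mathcal{P}$, supported on $Z(\mathbf{h})$, such that
\[\EE_\mu\,\#\{i:|v_i(1)|=1\}\ \ge\ d.\]
\end{thm}

\begin{proof}
Write $\nu(v)=\#\{i:|v_i(1)|=1\}$. For $\varepsilon>0$, let $\mu_\varepsilon$ maximize the continuous function
\[\Phi_\varepsilon(\mu)=\EE_\mu|v(1)|^2-\varepsilon^{-1}\sum_j\EE_\mu|h_j|^2\]
on the compact set $\mathcal{P}$. Since $\Phi_\varepsilon(\PP\otimes\delta_0)=0$, we have $\sum_j\EE_{\mu_\varepsilon}|h_j|^2\le\varepsilon N$. We will prove the following assertion.
\begin{enumerate}
\item[$(*)$] For every $\varepsilon>0$ we have $\EE_{\mu_\varepsilon}\nu\ge d$.
\end{enumerate}
Granting $(*)$, let $\mu$ be a weak limit point of the $\mu_\varepsilon$ as $\varepsilon\to0$. Each $h_j$ vanishes $\mu$-almost everywhere, so by invariance $\mu$ is supported on $Z(\mathbf{h})$. Since $\nu$ is upper semicontinuous on $\D_1$, we get $\EE_\mu\nu\ge d$, as required.

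Suppose that $(*)$ fails. Then there is an $\eta>0$ with $\EE_{\mu_\varepsilon}\#\{i:|v_i(1)|>1-\eta\}<d$. Define
\[H_{(\omega,v)}=\{\xi\in T_{(\omega,v)}:\ \xi_i(g)=0\text{ whenever }|v_i(g)|>1-\eta\}.\]
By Lemma \ref{lem:dim}, $d':=\dim_{\mu_\varepsilon}H>0$.

Sample $(\omega,v)$ from $\mu_\varepsilon$. Given $(\omega,v)$, let $\xi\in(\C^N)^\Gamma$ be the centred circular Gaussian field whose covariance is the orthogonal projection onto $H_{(\omega,v)}$. The law of $(\omega,v,\xi)$ is invariant and has the following properties.
\begin{enumerate}[$(a)$]
\item Every coordinate of $\xi$ has conditional variance at most $1$, and $\EE|\xi(1)|^2=d'$.
\item Almost surely, $\xi_i(g)=0$ whenever $|v_i(g)|>1-\eta$.
\item Almost surely, $dh_j(\xi)=0$. Indeed, the series \eqref{eq:rows} converges absolutely in conditional $L^2$. Its conditional variance is the squared norm of the restriction of $dh_j$ to $H_{(\omega,v)}$, which is zero.
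\end{enumerate}
For small $t>0$, let $\xi^t$ be obtained from $\xi$ by replacing with $0$ every coordinate of modulus greater than $t^{-1/4}$. Let $\zeta$ be an independent uniform point of the circle $|\zeta|=t$, and let $\mu^t$ be the law of $(\omega,v+\zeta\xi^t)$. If $t^{3/4}\le\eta$, then $v+\zeta\xi^t\in\D_1$ by $(b)$, so $\mu^t\in\mathcal{P}$. Averaging over $\zeta$ and using $(a)$ gives
\[\EE_{\mu^t}|v(1)|^2=\EE_{\mu_\varepsilon}|v(1)|^2+t^2\big(d'+o(1)\big).\]

For the penalty term, expand $h_j(\omega,v+\zeta\xi^t)=\sum_la_l\zeta^l$. This function is holomorphic for $|\zeta|<t^{1/4}$ and bounded by $B=\sup|h_j|$, so $|a_l|\le Bt^{-l/4}$. Its mean square over $|\zeta|=t$ is therefore
\[\sum_l|a_l|^2t^{2l}=|h_j(\omega,v)|^2+t^2|a_1|^2+O(t^3),\]
with a deterministic constant in the last term. By $(c)$ we have $a_1=dh_j(\xi^t)=-dh_j(\xi-\xi^t)$. By $(a)$, the conditional $L^2$ norms of the coordinates of $\xi-\xi^t$ tend to $0$ uniformly as $t\to0$. So \eqref{eq:rows} and Minkowski's inequality give $\EE|a_1|^2\to0$. Altogether,
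\[\Phi_\varepsilon(\mu^t)=\Phi_\varepsilon(\mu_\varepsilon)+t^2d'+o(t^2).\]
For small $t$ this contradicts the choice of $\mu_\varepsilon$.
\end{proof}

\section{Elliptic moduli problems on coverings}

\subsection{Uniform families}

An object on $\Omega\times M$ is \emph{uniform} if it is $\Gamma$-equivariant and smooth along $M$, with all derivatives along $M$ jointly continuous. Equivalently, it is a leafwise smooth object on the compact foliated space $(\Omega\times M)/\Gamma$. Every uniform vector bundle is a summand of a trivial one, and we use this to compare sections for different $\omega$.

\begin{defn}
A \emph{uniform elliptic problem} of order $k\geq1$ consists of uniform vector bundles $E$ and $F$ and a uniform fibre preserving map $p$ from a neighbourhood of the zero section of $J^k_M(E)$ to $F$. We require that $p$ be smooth along $M$ and the fibres, that $p(0)=0$, and that the linearization $L_\omega$ of $P_\omega=p_\omega\circ j^k$ at $0$ be elliptic for every $\omega$.
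\end{defn}

We usually drop $\omega$ from the notation, and all estimates are uniform in $\omega$. Write $P=L+\mathcal{R}$. The remainder $\mathcal{R}$ is a smooth map from a ball in $C_b^{k,\alpha}(E)$ to $C_b^{0,\alpha}(F)$ which vanishes to second order at $0$. It is holomorphic if $P$ is.

A bounded sequence in $C^{j,\alpha}_b$ \emph{converges locally} if it converges in $C^j$ on compact sets. A bounded sequence in $\ell^\infty(\Gamma)$ converges locally if it converges pointwise. A family of maps between such spaces is \emph{locally continuous} if it carries locally convergent sequences $(\omega_n,u_n)$ to locally convergent sequences. Uniform properly supported pseudodifferential operators have this property, and so does $\mathcal{R}$. The property is preserved by composition and by uniform limits.

\begin{defn}\label{defn:side}
An \emph{extension} of $(\Omega,\PP)$ is a $\Gamma$-space with an invariant measure and a continuous, equivariant, measure preserving map to $\Omega$. A \emph{side condition} is a locally continuous function $h(\omega,u)$ that is holomorphic in $u$ and satisfies $h(\omega,0)=0$. Here $\omega$ ranges over an extension, and $u$ over a fixed ball around $0$ in $C_b^{k,\alpha}(E_\omega)$. Random solutions obeying side conditions are understood to be defined over the extension.
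\end{defn}

\subsection{Lattice Kuranishi models}

A \emph{sampling operator} sends a section $u$ to $Su=\big(\int_M\langle u,gb_i\rangle\big)_{g\in\Gamma,\,i\le n}$. A \emph{synthesis operator} sends $w\in\ell^\infty(\Gamma)^m$ to $Kw=\sum_{g,i}w_i(g)\,ga_i$. Here the $a_i$ and $b_i$ are smooth sections that depend continuously on $\omega$ and are supported in a fixed compact subset of $M$, and $g$ acts on $\Omega\times M$. Both kinds of operator are equivariant and locally continuous. They are bounded between $\ell^\infty$ and every $C^{j,\alpha}_b$, and between $\ell^2$ and every $H^j$.

\begin{lem}\label{lem:finiterank}
Let $R$ be a uniform smoothing operator whose kernel is supported within bounded distance of the diagonal. Then $R=KS+\epsilon$, where $K$ is a synthesis operator, $S$ is a sampling operator, and $\epsilon$ is a smoothing operator of the same kind as $R$ with norm less than $\frac12$ on $C_b^{j,\alpha}$ and on $H^j$ for $0\le j\le k$.
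\end{lem}

\begin{proof}
Choose $\phi\in C_c^\infty(M)$ whose translates sum to $1$. Then $R$ is the sum of the translates of $\phi R$. The kernels of the operators $\phi R_\omega$ are supported in a fixed compact subset of $M\times M$ and depend continuously on $\omega$. They can therefore be approximated in $C^{k+1}$, uniformly in $\omega$, by finite sums $\sum_ia_i\otimes b_i^*$ supported in a slightly larger compact set. Summing the translates gives $KS$. The kernel of $R-KS$ has bounded propagation and is as small in $C^{k+1}$ as we wish. This gives the norm bounds, using Schur's test for the Sobolev spaces.
\end{proof}

In this situation $(1-\epsilon)^{-1}=1+\epsilon(1-\epsilon)^{-1}$ is locally continuous and is bounded on $C_b^{j,\alpha}$ for \emph{all} $j$.

\begin{cons}\label{cons:model}
The operator $L$ has a uniform properly supported parametrix $Q$ \cite[Chapter VII]{MS}. By Lemma \ref{lem:finiterank} we can write
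\[1-LQ=KS_1+\epsilon_1,\qquad 1-QL=K_0S+\epsilon_0,\]
where $K$ is defined on $\ell^\infty(\Gamma)^m$ and $S$ takes values in $\ell^\infty(\Gamma)^n$. For $y=(u,w)$ in $\mathcal{Y}=C_b^{k,\alpha}(E)\oplus\ell^\infty(\Gamma)^m$, put
\[\tilde Ly=Lu-Kw,\qquad\tilde P(y)=P(u)-Kw,\qquad\tilde Sy=(Su,w)\in\ell^\infty(\Gamma)^N,\]
where $N=n+m$. Define
\[G=(Q,-S_1)\circ(1-\epsilon_1)^{-1},\qquad J(v',w)=\big((1-\epsilon_0)^{-1}(QKw+K_0v'),\ w\big).\]
The two parametrix identities say that $\tilde LG=1$, and that $J\tilde S$ is the identity on $\ker\tilde L$. The operator $\tilde\Pi=1-G\tilde L$ is a projection onto $\ker\tilde L$. Hence
\[\Pi=\tilde S\,\tilde\Pi\,J\]
is an idempotent, and $\tilde S:\ker\tilde L\to\im\Pi$ is an isomorphism with inverse $\tilde\Pi J$. All of this holds equally for $H^k$ and $\ell^2$.

Let $\Psi(y)=y+G\mathcal{R}(u)$, so that
\begin{equation}\label{eq:straight}
\tilde P=\tilde L\circ\Psi.
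\end{equation}
Choose $r>0$ so small that, on the closed ball of radius $r$ in $\mathcal{Y}$, the map $G\mathcal{R}$ is $\frac12$-Lipschitz and $P$ is uniformly elliptic. Then $\Psi$ maps an open neighbourhood $\mathcal{V}$ of $0$ diffeomorphically onto the open ball of radius $r/2$, and $\|\Psi^{-1}(x)\|\le2\|x\|$. The inverse is the uniform limit of its Picard iterates. So it is equivariant and locally continuous, and it is holomorphic if $P$ is. For $v$ in a small ball of $\ell^\infty(\Gamma)^N$, define $u(v)$ and $\kappa(v)$ by
\[\big(u(v),\kappa(v)\big)=\Psi^{-1}(\tilde\Pi Jv).\]
By \eqref{eq:straight} we have $P(u(v))=K\kappa(v)$.
\end{cons}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Assertion $(1)$ is contained in Construction \ref{cons:model}.

We prove $(3)$. The operator $L:H^k\to L^2$ is Fredholm in the sense of Breuer, with index $\ind_\PP L$ \cite{Br,MS}. The operator $\tilde L$ differs from $L\oplus0$ by a map whose domain $\ell^2(\Gamma)^m$ has finite von Neumann dimension. It therefore has index $\ind_\PP L+m$. Since $\tilde L$ is surjective, this number is the dimension of its $L^2$-kernel, and that kernel is isomorphic to $\im_{\ell^2}\Pi$.

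For $(2)$, let $\mathcal{V}^\infty$ be the intersection of $\mathcal{V}$ with the Fr\'echet space $\mathcal{Y}^\infty=C_b^\infty(E)\oplus\ell^\infty(\Gamma)^m$. If $\Psi(u,w)=x$, then $P(u)=\tilde Lx+Kw$. By interior Schauder estimates, $u$ is of class $C_b^{j,\alpha}$ whenever $x$ is, for each $j\geq k$. The same argument for the linearized equation shows that the derivative of $\Psi$ is invertible at each of these levels. So $\Psi$ is a diffeomorphism from $\mathcal{V}^\infty$ onto an open subset of $\mathcal{Y}^\infty$. By \eqref{eq:straight} it identifies $\tilde P$ with the split surjection $\tilde L$.

We now use that pullbacks along submersions of convenient manifolds are preserved by the embedding into $\dstack$ \cite[Sections 2.2 and 3.1]{St}. First, the derived fibre $\tilde P^{-1}(0)\subset\mathcal{V}^\infty$ is an ordinary manifold, which $\tilde S\Psi$ identifies with a neighbourhood of $0$ in $\im\Pi$. Second, the derived fibre of the projection $w:\mathcal{V}^\infty\to\ell^\infty(\Gamma)^m$ is an open subset $\mathcal{U}_0$ of $C_b^\infty(E)$. Computing the derived fibre of $(\tilde P,w)$ in the two possible orders gives a pullback square
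\[
\begin{tikzcd}
\Sol_b(P)|_{\mathcal{U}_0}\ar[r]\ar[d]&\tilde P^{-1}(0)\ar[d,"w"]\\
{*}\ar[r,"0"]&\ell^\infty(\Gamma)^m.
\end{tikzcd}
\]
Under the identification above, the right vertical map is $\kappa$.
\end{proof}

\subsection{The nonlinear index theorem}

We prove a slightly more precise form of the first assertion of Theorem \ref{thm:index}.

\begin{prop}\label{prop:index}
Let $P$ be holomorphic of index $d$, and let $S$ be as in Construction \ref{cons:model}. There are $C,\delta_0>0$ with the following property. For $0<\delta<\delta_0$ and side conditions of density $c<d$, there is a random solution obeying them with $\|u\|_{C^{k,\alpha}}\le C\delta$ and
\[\EE\,|Su(1)|^2\ge\tfrac14(d-c)\,\delta^2.\]
\end{prop}

\begin{proof}
Pull Construction \ref{cons:model} back to the extension on which the side conditions $h_j$ are defined. This changes neither the constants nor the dimensions. For small $\delta$, consider the system of observables on $\Omega\times\D_2$ formed by the components of
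\[(v-\Pi v)(1),\qquad\kappa(\delta v)(1),\qquad h_j\big(\omega,u(\delta v)\big).\]
The first group is linear and cuts out $\im_{\ell^2}\Pi$, which has dimension $d+m$. The other two groups have densities at most $m$ and $c$. By Remark \ref{rmk:count}, the system has virtual dimension at least $d-c$.

Let $\mu$ be the measure given by Theorem \ref{thm:krull}, and put $u=u(\delta v)$. Then $\|u\|\le C\delta$. Almost surely, $P(u)=K\kappa(\delta v)=0$ and the side conditions hold. Moreover
\[\delta v=\Pi(\delta v)=\tilde S\Psi(u,0)=(Su,0)+\tilde SG\mathcal{R}(u).\]
The last term is $O(\delta^2)$ in $\ell^\infty$, so it is at most $\delta/2$ once $\delta_0$ is small. Hence every index $i$ with $|v_i(1)|=1$ belongs to a component of $Su(1)$ of modulus at least $\delta/2$. The expected number of such indices is at least $d-c$.
\end{proof}

The quantity $|Su(1)|^2$ is bounded by a constant times the integral of $|u|^2$ over finitely many translates of $\mathcal{K}$. By invariance, Proposition \ref{prop:index} therefore implies part $(1)$ of Theorem \ref{thm:index}.

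\subsection{Mean dimension}

Suppose that $\Gamma$ is infinite and amenable. Let $\mathcal{S}_\omega$ be the set of solutions of $P_\omega(u)=0$ with $\|u\|_{C^{k,\alpha}}\le\delta$.

\begin{defn}
For finite $T\subset\Gamma$, let $\mathcal{N}(T,\varepsilon)$ be the least number such that every $\mathcal{S}_\omega$ can be covered by that many sets of diameter at most $\varepsilon$ in the seminorm $\sup_{T\mathcal{K}}|u|$. By the Ornstein--Weiss lemma (see \cite{LW}), $|T|^{-1}\log\mathcal{N}(T,\varepsilon)$ has a limit $s(\varepsilon)$ as $T$ becomes more and more invariant. The \emph{metric mean dimension relative to $\Omega$} is
\[\mdim=\liminf_{\varepsilon\to0}\frac{s(\varepsilon)}{\log(1/\varepsilon)}.\]
\end{defn}

This does not depend on $\mathcal{K}$. We enlarge $\mathcal{K}$ so that $Su(1)$ depends only on $u|_{\mathcal{K}}$.

\begin{proof}[Proof of part $(2)$ of Theorem \ref{thm:index}]
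Suppose that $\mdim<2d''$, where $d''<d'<d$. Note that $d\le n$, because $d+m\le N$. By Proposition \ref{prop:index} there is an $a>0$ with the following property.
\begin{enumerate}
\item[$(*)$] Any side conditions of density at most $d'$ are obeyed by a random solution with values in the sets $\mathcal{S}_\omega$ and with $\EE|Su(1)|^2\ge2a$.
\end{enumerate}
Let $b$ be a bound for $|Su(1)|^2$ on all the $\mathcal{S}_\omega$. We will contradict $(*)$ with random linear side conditions.

For finite $T\subset\Gamma$, let $S_Tu\in\C^{n|T|}$ be the restriction of $Su$ to $T$. Let $A_T$ be a uniformly random $q\times n|T|$ matrix with orthonormal rows, where $q=\lfloor d'|T|\rfloor$. Call $T$ \emph{bad} for $\omega$ if some $u\in\mathcal{S}_\omega$ has $A_TS_Tu=0$ and $|S_Tu|^2\ge a|T|$.

Take a minimal cover of $\mathcal{S}_\omega$. In each member that contains a solution with $|S_Tu|^2\ge a|T|$, choose one such solution $u_*$. If $T$ is bad, then $|A_TS_Tu_*|^2\le C_1\varepsilon^2|T|$ for one of the $u_*$. For a fixed unit vector $e$, the variable $|A_Te|^2$ has the Beta distribution with parameters $(q,n|T|-q)$. It is therefore at most $s$ with probability at most $2^{n|T|}s^q$. If $\mathcal{N}(T,\varepsilon)\le\varepsilon^{-2d''|T|}$, it follows that
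\[\mathrm{Prob}(T\text{ is bad for }\omega)\le\varepsilon^{-2}\big(C_2\,\varepsilon^{2(d'-d'')}\big)^{|T|},\]
where $C_2$ is independent of $\omega$, $T$ and $\varepsilon$. Fix $\varepsilon$ such that the bracket is at most $\frac12$ and $s(\varepsilon)<2d''\log(1/\varepsilon)$. Then every sufficiently invariant $T$ is bad with probability less than $a/b$.

By \cite{DHZ}, $\Gamma$ can be tiled by translates of finitely many finite sets, each as invariant as we wish. By amenability, the orbit closure of such a tiling, with a marked point in each tile, carries an invariant measure. Sample a tiling from this measure independently of $\omega$, and attach an independent $A_T$ to each tile. This defines an extension of $(\Omega,\PP)$. The equations $A_TS_Tu=0$, placed at the marked points, are side conditions of density at most $d'$.

Take any random solution in the sets $\mathcal{S}_\omega$ that obeys them, and let $T$ be the tile containing $1$. By invariance,
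\[\EE|Su(1)|^2=\EE\big(|T|^{-1}|S_Tu|^2\big)\le a+b\cdot\mathrm{Prob}(T\text{ is bad})<2a.\]
This contradicts $(*)$.
\end{proof}

\section{Application: injective algebraic cellular automata}

We prove Theorem \ref{thm:ax}. Let $\tau$ be injective, with memory set $\Sigma\ni1$, and let $n=\dim V$. The automaton acts independently on the left cosets of the subgroup generated by $\Sigma$, so we may assume that $\Gamma$ is countable. For finite $F\subset\Gamma$, the automaton induces a morphism $\tau_F:V^{F\Sigma}\to V^F$. Let $U_F$ be its image.

\subsection{Flatness}

\begin{prop}\label{prop:flat}
Every $\tau_F$ is flat. In particular, $U_F$ is open and dense in $V^F$.
\end{prop}

\begin{proof}
Put $F'=F\Sigma$. Source and target are smooth and connected, so it suffices to show that no fibre of $\tau_F$ has an irreducible component $\Delta$ of codimension $a<n|F|$. Suppose that there is one.

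Let $\Omega$ be the $\Gamma$-space of subsets $\Lambda\subset\Gamma$ for which the blocks $gF'$, $g\in\Lambda$, are pairwise disjoint. It has an invariant measure with $t=\PP(1\in\Lambda)>0$. Indeed, give the elements of $\Gamma$ independent uniform labels, and keep $g$ if its label is the largest in $gF'F'^{-1}$.

Choose a set $I$ consisting of $a$ of the coordinates of $(\C^n)^{F'}$. Choose a holomorphic embedding $\psi$ into $\Delta$ of the polydisc of radius $3$ in the remaining coordinates. Choose also a holomorphic embedding $\psi_0$ into $V$ of the polydisc of radius $3$ in $\C^n$. For $v\in\D_2\subset(\C^n)^\Gamma$, define $x(\Lambda,v)\in V^\Gamma$ by applying $\psi$ on each block and $\psi_0$ at each site outside the blocks.

The point $\tau(x(\Lambda,0))(1)$ takes finitely many values. Choose a coordinate chart centred at each of them. After shrinking the images of $\psi$ and $\psi_0$, the point $\tau(x(\Lambda,v))(1)$ stays in the corresponding chart. Consider the following observables.
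\begin{enumerate}[$(1)$]
\item The $n$ coordinates of $\tau(x(\Lambda,v))(1)$. Since $\Delta$ lies in a fibre of $\tau_F$, these vanish identically when $1\in\Lambda F$. Their total density is thus at most $n(1-|F|t)$.
\item The $a$ coordinates of $v$ that belong to $I$, multiplied by the indicator function of $1\in\Lambda$. Their total density is $at$.
\end{enumerate}
By Remark \ref{rmk:count}, this system has virtual dimension at least $(n|F|-a)t>0$. Theorem \ref{thm:krull} gives a zero $(\Lambda,v)$ with $v\ne0$. By $(1)$, $\tau(x(\Lambda,v))=\tau(x(\Lambda,0))$. By $(2)$, the coordinates of $v$ that $\psi$ ignores are zero, so $x(\Lambda,v)\ne x(\Lambda,0)$. This contradicts injectivity.
\end{proof}

\begin{lem}\label{lem:inverse}
There are a finite set $F_0\ni 1$ and a morphism $\sigma:U_{F_0}\to V$ such that $\sigma(\tau(x)|_{F_0})=x(1)$ for all $x\in V^\Gamma$.
\end{lem}

\begin{proof}
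For $F\ni1$, consider the constructible set of pairs $(x,x')$ in $V^{F\Sigma}$ with $\tau_F(x)=\tau_F(x')$ and $x(1)\ne x'(1)$. Over an uncountable algebraically closed field, a countable inverse system of nonempty constructible sets has nonempty limit \cite{Gr2,CC}. Since $\tau$ is injective, one of these sets is empty, say for $F=F_0$.

Thus $x\mapsto x(1)$ factors through a map $\sigma:U_{F_0}\to V$. It is continuous in the classical topology, because the flat map $\tau_{F_0}$ is open. It is rational, because its graph is constructible and we are in characteristic zero. A continuous rational map on a smooth variety is holomorphic by Riemann's extension theorem, and hence is a morphism.
\end{proof}

The translates of $\sigma$ give morphisms $U_{FF_0}\to V^F$. These are inverse to the $\tau_F$ as maps between the inverse systems $\{V^F\}$ and $\{U_F\}$. To prove Theorem \ref{thm:ax}, it therefore remains to show that $U_F=V^F$ for every $F$.

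\subsection{Surjectivity}

The argument is an equivariant relative of Borel's cohomological proof of Ax's theorem \cite{Bo}. We use Kaplansky's theorem \cite{Ka} in the following form: a surjective endomorphism of a finitely generated free $\Q\Gamma$-module is bijective.

Call a $\Q\Gamma$-module \emph{balanced} if it is the cokernel of an injective endomorphism of a finitely generated free module. An extension of balanced modules is balanced, by the horseshoe lemma. A balanced projective module $B$ satisfies $(\Q\Gamma)^r\cong(\Q\Gamma)^r\oplus B$, so it vanishes by Kaplansky's theorem.

\begin{lem}\label{lem:balanced}
Let $R$ be a finite dimensional connected graded-commutative $\Q$-algebra. Let $A=\bigotimes_{g\in\Gamma}R$, and let $\phi$ be a $\Gamma$-equivariant graded algebra endomorphism of $A$ that is bijective in degrees less than $j$, where $j\geq1$.
\begin{enumerate}[$(1)$]
\item If $\phi$ is injective in degree $j$, then its cokernel in degree $j$ is balanced.
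\item If $\phi$ is surjective in degree $j$, then its kernel in degree $j$ is balanced.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\hat A$ be the graded-commutative algebra generated by $A^{<j}$, subject only to the relations of $A$ in degrees less than $j$. The assignment $A\mapsto\hat A$ is truncation followed by its left adjoint. It is functorial and preserves tensor products, so $\hat A=\bigotimes_g\hat R$. Moreover $\phi$ induces an automorphism of $\hat A$.

In degree $j$, the map $\hat A\to A$ is bijective on the summands that involve at least two tensor factors. On the remaining summands it is $\bigoplus_g(\hat R^j\to R^j)$. Let $D$ be its image. We obtain exact sequences, compatible with $\phi$,
\[0\to \mathrm{Rel}\to\hat A^j\to D\to0,\qquad0\to D\to A^j\to\mathrm{Gen}\to0,\]
in which $\mathrm{Rel}$ and $\mathrm{Gen}$ are finitely generated and free. By the snake lemma, $\phi$ is injective on $\mathrm{Rel}$ and surjective on $D$. Furthermore $\ker(\phi|_D)\cong\mathrm{Rel}/\phi(\mathrm{Rel})$, which is balanced.

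In case $(1)$, $\phi$ is bijective on $D$. It is therefore injective on $\mathrm{Gen}$, and its cokernel on $A^j$ is $\mathrm{Gen}/\phi(\mathrm{Gen})$. In case $(2)$, $\phi$ is surjective on $\mathrm{Gen}$, hence bijective there. Its kernel on $A^j$ is then $\ker(\phi|_D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ax}]
Suppose that some closed set $Z_F=V^F\setminus U_F$ is nonempty. Let $c\ge1$ be the least codimension of any $Z_F$. We use rational cohomology. Put
\[A=\varinjlim_FH^*(V^F)=\bigotimes_{g\in\Gamma}H^*(V).\]
By Lemma \ref{lem:inverse}, $\tau$ identifies $\varinjlim_FH^*(U_F)$ with $A$. Under this identification, restriction from $V^F$ to $U_F$ becomes the endomorphism $\phi=\tau^*$ of $A$.

The local cohomology $H^i_{Z_F}(V^F)$ vanishes for $i<2c$. For $i=2c$ it has a basis indexed by the components of $Z_F$ of codimension $c$. For $F\subset F_1$, the preimage of such a component is a component of $Z_{F_1}$. Hence $B=\varinjlim_FH^{2c}_{Z_F}(V^F)$ is a nonzero permutation module. Each basis element is a subset of $V^\Gamma$ that depends on a finite nonempty set of sites, so its stabilizer is finite. Thus $B$ is a nonzero projective $\Q\Gamma$-module.

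The long exact sequences of local cohomology show that $\phi$ is bijective in degrees less than $2c-1$, and that
\[0\to A^{2c-1}\xrightarrow{\ \phi\ }A^{2c-1}\to B\to A^{2c}\xrightarrow{\ \phi\ }A^{2c}\]
is exact. By Lemma \ref{lem:balanced}$(1)$, the cokernel of $\phi$ in degree $2c-1$ is balanced.

For the kernel in degree $2c$ we use weights. If $Y$ is smooth, then $W_iH^i(Y)$ is the image of the cohomology of any smooth compactification of $Y$ \cite[Corollaire 3.2.17]{De}. Consider the subalgebra $A_{\mathrm{pure}}=\bigoplus_iW_iA^i$. By the K\"unneth formula it is the tensor product over $\Gamma$ of copies of $\bigoplus_iW_iH^i(V)$. A compactification of $V^F$ also compactifies $U_F$, so $\phi$ is surjective on $A_{\mathrm{pure}}$ in every degree. It is injective in degrees less than $2c$. The kernel of $\phi$ on $A^{2c}$ is spanned by cycle classes, so it lies in $A_{\mathrm{pure}}$. By Lemma \ref{lem:balanced}$(2)$, applied to $A_{\mathrm{pure}}$, this kernel is balanced.

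So $B$ is an extension of balanced modules. Being balanced and projective, it is zero, which is a contradiction. Hence $U_F=V^F$ for all $F$, and $\sigma$ defines an algebraic cellular automaton inverse to $\tau$.
\end{proof}

\section{Application: aspherical four-manifolds}

Let $X$ be as in Theorem \ref{thm:novikov}. Give it a Riemannian metric, and orient it so that its signature is nonnegative. Let $M$ be its universal cover.

\subsection{Bounded random harmonic forms}

\begin{prop}\label{prop:form}
There are a $\Gamma$-space $Y$ with an invariant measure and a smooth equivariant closed $2$-form $\beta$ on $M$, with values in $C(Y;\R)$, such that $\int_X\EE(\beta\wedge\beta)>0$.
\end{prop}

\begin{proof}
Consider the elliptic operator $L(f,\beta)=df+d^*\beta$ from $(\Lambda^0\oplus\Lambda^2_+)\otimes\C$ to $\Lambda^1\otimes\C$. By Atiyah's theorem, its $L^2$-index on $M$ is
\[1-b_1(X)+b_2^+(X)=\tfrac12\big(\chi(X)+\mathrm{sign}(X)\big)>0.\]
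Apply Theorem \ref{thm:index} with the side condition that $f$ vanish on a Bernoulli random subset of an orbit, with positive parameter smaller than the index. We obtain a bounded random solution $(f,\beta)$ that is not almost surely zero. Let $Y$ be the support of its law. By elliptic regularity, all derivatives of $f$ and $\beta$ are continuous on $Y\times M$.

Applying $d^*$ to the equation gives $\Delta f=0$. The form $\EE(\bar f\,{*df})$ is invariant, so it descends to $X$, and Stokes' theorem gives $\int_X\EE|df|^2=0$. Thus $f$ is almost surely constant. Since $\Gamma$ is infinite, the side condition then forces $f=0$. Hence $\beta$ is coclosed and self-dual, and so closed. Replacing $\beta$ by its real or its imaginary part, we get $\int_X\EE(\beta\wedge\beta)=\int_X\EE|\beta|^2>0$.
\end{proof}

If $X$ is a rational homology sphere, the only solutions of $L$ on $X$ itself are the constants. The side condition is what produces new ones.

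\subsection{Almost flat bundles}

The rest of the proof follows Hanke and Schick \cite{HS}, with a random $2$-form in place of a periodic one. We use two published results.
\begin{enumerate}[$(1)$]
\item If $\ch(h)$, for $h\in K_0(B\Gamma)$, pairs nontrivially with the ring generated by cohomology of degree at most $2$, then the assembly of $h$ has infinite order in $K_0(C^*_{\max}\Gamma)$ \cite{HS}.
\item Let $W$ be a bundle on $X$ of finitely generated projective modules over a unital $C^*$-algebra with a trace $\operatorname{tr}$. Then $\operatorname{tr}\langle[W],h\rangle=\langle\ch_{\operatorname{tr}}(W),\ch(h)\rangle$ for $h\in K_0(X)$, where $\ch_{\operatorname{tr}}$ is the Chern--Weil class of a connection \cite{Sc}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:novikov}]
Let $h\in K_0(X)=K_0(B\Gamma)$ have infinite order. By $(1)$ we may assume that $\ch(h)$ has a nonzero component in $H_4(X;\Q)$.

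Let $Y$ and $\beta$ be as in Proposition \ref{prop:form}. Since $M$ is contractible, $\beta=d\theta$ for a $1$-form $\theta$ with values in $C(Y;\R)$. For each $g\in\Gamma$ we have $g\theta-\theta=d\phi_g$ for a function $\phi_g$, which we normalize to vanish at a base point. The expression
\[z(g,g')=\phi_g+g\phi_{g'}-\phi_{gg'}\]
is constant on $M$, and it defines a $2$-cocycle with values in $C(Y;\R)$. For $t>0$, let $\mathcal{M}_t$ be the crossed product of $L^\infty(Y)$ by $\Gamma$, twisted so that its canonical unitaries satisfy $u_gu_{g'}=e^{itz(g,g')}u_{gg'}$. It has a trace that extends $\EE$. The formula
\[(g\cdot s)(x)=e^{-it\phi_g(x)}\,u_g\,s(g^{-1}x)\]
defines an action of $\Gamma$ on $C^\infty(M;\mathcal{M}_t)$. This action commutes with right multiplication by $\mathcal{M}_t$ and preserves the connection $d-it\theta$. We obtain a bundle $W_t$ of $\mathcal{M}_t$-modules on $X$ with curvature $-it\beta$. By $(2)$,
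\begin{equation}\label{eq:poly}
\operatorname{tr}\langle[W_t],h\rangle=\big\langle\EE\,e^{t\beta/2\pi},\ \ch(h)\big\rangle.
\end{equation}
By Proposition \ref{prop:form}, this is a polynomial in $t$ with nonzero quadratic coefficient.

Put $\mathcal{A}=\prod_l\mathcal{M}_{1/l}$ and $\mathcal{I}=\bigoplus_l\mathcal{M}_{1/l}$. The transition functions of the bundles $W_{1/l}$ are uniformly Lipschitz, so these bundles assemble to a bundle $W$ of $\mathcal{A}$-modules. As $t\to0$, the elements $tz(g,g')$ and $t\phi_g(x)$ tend to zero in norm. Hence $g\mapsto u_g$ defines a homomorphism $C^*_{\max}\Gamma\to\mathcal{A}/\mathcal{I}$, and the reduction of $W$ modulo $\mathcal{I}$ is the associated flat bundle. Therefore the assembly of $h$ and the class $\langle[W],h\rangle\in K_0(\mathcal{A})$ have the same image in $K_0(\mathcal{A}/\mathcal{I})$.

Suppose that the assembly of $h$ has finite order. Then a nonzero multiple of $\langle[W],h\rangle$ comes from $K_0(\mathcal{I})=\bigoplus_lK_0(\mathcal{M}_{1/l})$. So \eqref{eq:poly} vanishes at $t=1/l$ for all but finitely many $l$, which is impossible. This proves rational injectivity on $K_0$.

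Finally, if $b_1(X)=0$, then $\chi(X)\ge2$ and $K_1(X)\otimes\Q=0$. The whole assembly map is then rationally injective, which implies the Novikov conjecture by the theorem of Mishchenko and Kasparov \cite{Kas}.
\end{proof}

\end{document}
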